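# Perfect Crystals and the Spectrum of Integrable Spin Chains

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Perfect crystals were invented in [KMN1], [KMN2] to solve the lattice models built from quantum $R$-matrices. Their later theory, including the limits and geometric liftings of [KNO], grew out of that use. Let $W$ be a finite-dimensional module over a quantum affine algebra, with crystal $B$ and normalized $R$-matrix $\check R(z)$. The transfer matrices of the vertex model commute with the Hamiltonian
$$H=\sum_k h_k,\qquad h=-\check R'(1),$$
where $h_k$ is $h$ acting on the sites $k,k+1$. At $q=0$ the matrix $h$ is diagonal, and its entries form the energy function $E\colon B\otimes B\to\mathbb Z$. If $B$ is perfect of level $\ell$, each weight $\lambda$ in the set $P_\ell^+$ of dominant classical weights of level $\ell$ determines a periodic path $p_\lambda$. Translation permutes these paths through a permutation $\sigma$ of $P^+_\ell$ (see 6.1).

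The solutions of the models in [KMN1], [DFJMN], [IIJMNT] start from the postulate that this picture survives for $0<q<1$. Its basic part concerns the Hamiltonian alone. We write $H_L$ for the Hamiltonian on a ring of $L$ sites.

**Conjecture 1.1.** *Let $B$ be perfect of level $\ell$, and let $0<q<1$.*

(i) *The periodic ground states of the infinite chain form a simplex whose vertices are indexed by $P_\ell^+$.*

(ii) *There are $\mathfrak e\in\mathbb R$ and $a,\gamma>0$ such that, for large $L$, exactly $\#\{\lambda\mid\sigma^L\lambda=\lambda\}$ eigenvalues of $H_L$ lie within $e^{-aL}$ of $\mathfrak eL$, and all others exceed $\mathfrak eL+\gamma$.*

The rigorous results known to us at arbitrary $q$ concern the six-vertex model and the spin-$\frac12$ XXZ chain. They include Néel order [ADW], the correlation length [DGHMT] and Baxter's formulas [BF], and they use positivity of the weights or the rank one Bethe equations. For general $W$ and small $q$, perturbation theory [BKU] is available. However, the paths $p_\lambda$ of higher level are not all related by symmetries, and perturbation theory alone does not show that they remain degenerate.

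We prove the conjecture by showing that the crystal controls the whole spectrum. This holds whether or not $B$ is perfect. Our hypothesis (A), stated in 3.1, covers every tensor product of Kirillov–Reshetikhin (KR) modules of nonexceptional type, and the fundamental modules of every type.

Let $\bar E$ be the least mean value of $E$ along a cyclic word in $B$. Call $b\otimes b'$ a *defect* if it occurs in no cyclic word of mean $\bar E$. Let $\mathcal N_L\ge0$ be the diagonal operator on $(\mathbb C^B)^{\otimes L}$ with entries $\sum_{k\in\mathbb Z/L}\bigl(E(b_k\otimes b_{k+1})-\bar E\bigr)$.

**Theorem 1.2.** *Let $W$ satisfy* (A), *and let $0<q<1$. There are constants $\mathfrak e\in\mathbb R$ and $a,c,C>0$ and a translation invariant, exponentially decaying, time-dependent interaction, generating unitaries $U_L$ on the rings and an automorphism $\mu$ of the infinite chain, with the following properties.*

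(i) *For all large $L$,*
$$c\,\mathcal N_L-e^{-aL}\ \le\ U_L^*H_LU_L-\mathfrak eL\ \le\ C\,\mathcal N_L+e^{-aL}.$$
*Hence, for every $j$, the same inequalities relate the $j$-th eigenvalue of $H_L-\mathfrak eL$ to the $j$-th entry of $\mathcal N_L$ in increasing order.*

(ii) *A periodic state $\omega$ is a ground state of $H$ if and only if $\omega\circ\mu^{-1}$ has no defects. For any ground state $\omega$, the expected total number of defects of $\omega\circ\mu^{-1}$ is finite.*

**Theorem 1.3.** *Suppose moreover that $B$ is perfect of level $\ell$ and $\mathfrak g\ne A_2^{(2)}$. Then Conjecture 1.1 holds. The pure periodic ground states are $\omega_\lambda=p_\lambda\circ\mu$, where $p_\lambda$ is regarded as a product state. The low-lying eigenvalues of $H_L$ have a spectral subspace with an orthonormal basis $\{\Omega_\lambda\mid\sigma^L\lambda=\lambda\}$ such that, for every local operator $A$,*
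$$\langle\Omega_\lambda,A\,\Omega_{\lambda'}\rangle=\delta_{\lambda\lambda'}\,\omega_\lambda(A)+O(e^{-aL}).$$

The proof uses neither the Bethe ansatz nor positivity of the weights. Averaging the commuting Hamiltonians over the circle $|z|=1$ gives a quasi-local charge $N$ with integer spectrum. The boost operator shows that $H$ and $N$ are comparable. An integer spectrum cannot move with $q$, so $N$ is conjugate to its value at $q=0$, which is the energy function.

The boost operator comes from [T], [Th], and the deduction of integrality from periodicity is Baxter's argument for corner transfer matrices [Ba]. The deformation in $q$ is a form of quasi-adiabatic continuation [HW], [BMNS]; for integer charges compare [KS]. The comparison of $H$ with $N$ is related in spirit to the absence of energy currents in equilibrium [KSp]. We do not compute the correlation functions $\omega_\lambda(A)$, and we do not decide whether non-periodic ground states exist.

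The paper is arranged as follows. §2 collects facts on spin chains, and §3 prepares the $R$-matrices and energy functions. The charge $N$ is constructed and studied in §4. Theorem 1.2 is proved in §5 and Theorem 1.3 in §6.

## 2. Spin chains

Positive constants $C$ and $a$ may change from line to line.

### 2.1 Interactions

Let $\mathfrak A$ be the quasi-local $C^*$-algebra of the chain $\bigotimes_{k\in\mathbb Z}\mathbb C^B$, and $\tau$ the translation. Let $\Pi_r$ be the normalized partial trace onto the sites $[-r,r]$. Set
$$\mathcal E:=\{x\in\mathfrak A\mid \|x-\Pi_rx\|\le Ce^{-ar}\text{ for some }C,a>0\text{ and all }r\}.$$
A *family* in $\mathcal E$ is norm continuous, with $C,a$ uniform on compact sets of parameters.

For $x\in\mathcal E$ put $x_k:=\tau^kx$. The capital letter $X$ denotes the formal sum $\sum_kx_k$, with *density* $x$. We write $X\equiv Y$ if the derivations $[X,\cdot\,]$ and $[Y,\cdot\,]$ agree. On the ring we set $X_L:=\sum_{k\in\mathbb Z/L}\tau^k\Pi_{L/4}x$.

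We use the following standard consequences of the Lieb–Robinson bound (see [NSY]).

(a) $[X,y]\in\mathcal E$ for $y\in\mathcal E$. We write $[X,Y]$ for the sum with this density. A self-adjoint $X$ generates automorphisms $\alpha_t^X=\mathrm{Ad}\,e^{itX}$, and a family $X(t)$ generates a time-dependent flow. These flows commute with $\tau$ and preserve $\mathcal E$. Their derivatives in parameters are given by Duhamel's formula.

(b) $[X_L,Y_L]=[X,Y]_L+O(e^{-aL})$. If a family generates $\mu$ on the line and $U_L$ on the ring, then $U_L^*(\Pi_{L/4}y)U_L=\Pi_{L/4}\mu(y)+O(e^{-aL})$.

**Lemma 2.1.** *$X\equiv0$ if and only if $x=\mathrm{tr}(x)+z-\tau z$ with $z\in\mathcal E$. In that case $X_L=\mathrm{tr}(x)L+O(e^{-aL})$.*

*Proof.* Suppose $X\equiv0$. Let $F_n$ trace out the sites $<n$, and put $x^{(k)}:=(F_{-k}-F_{1-k})x$. Then $\|x^{(k)}\|\le Ce^{-a|k|}$ and $\sum_kx^{(k)}=x-\mathrm{tr}(x)$. Integrating over the unitaries $V$ at the site $0$, we get
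$$\sum_k\tau^kx^{(k)}=\sum_k(F_0-F_1)x_k=F_0\int V^*[V,X]\,dV=0 .$$
Thus $x-\mathrm{tr}(x)=\sum_k(1-\tau^k)x^{(k)}$. Dividing each $1-\tau^k$ by $1-\tau$ gives $z$. The other assertions are clear. ∎

### 2.2 Ground states

Let $x\in\mathcal E$ be self-adjoint. A state $\omega$ is a *ground state* of $X$ if $\omega(A^*[X,A])\ge0$ for all local $A$. This is a property of $\omega$ and the flow $\alpha^X$, so it is transported by automorphisms. Let $e(X)$ be the minimum of $\psi(x)$ over translation invariant states $\psi$. We recall two facts [BR, §6.2.7].

(c) A ground state minimizes the energy of the terms meeting a finite interval, among the states that agree with it outside that interval.

(d) A periodic state is a ground state if and only if its translation average $\psi$ satisfies $\psi(x)=e(X)$.

**Lemma 2.2.** *There is $C$ such that $\sum_{k\in J}x_k\ge e(X)|J|-C$ for all intervals $J$, and $X_L\ge e(X)L-C$ for all $L$.*

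*Proof.* Restrict a state to $J$, or cut the ring open, and repeat the result periodically. The energy per period changes by a bounded amount, and it is at least $e(X)$ times the period. ∎

### 2.3 Linearly growing couplings

**Lemma 2.3.** *Let $K_k(t)$ be self-adjoint operators on the sites $k,k+1$, continuous in $t$ and zero for almost all $k$, with $\|K_k(t)\|\le M(1+|k|)$. Let $V$ be a propagator of $\sum_kK_k(t)$ over a time at most $2\pi$. There are $\kappa,C,a$, depending only on $M$, with the following property. If $A$ is supported in $[-m,m]$, $m\geq 1$, and $r\ge\kappa m$, then $VAV^*$ is within $Ce^{-ar}\|A\|$ of an operator supported in $[-r,r]$. This operator depends only on $A$ and the couplings inside $[-r,r]$.*

*Proof.* The Lieb–Robinson velocity on $[-2\rho,2\rho]$ is $O(\rho)$. So there is $t_0>0$, independent of $\rho$, such that for times up to $t_0$ an operator $A'$ on $[-\rho,\rho]$ may be evolved with the couplings in $[-2\rho,2\rho]$ alone, with error $Ce^{-\rho/4}\|A'\|$. Apply this $s=\lceil2\pi/t_0\rceil$ times, starting from $\rho=\lfloor2^{-s}r\rfloor$. ∎

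In particular, for a self-adjoint two-site operator $h$, the *boost* $K:=\sum_kk\,h_k$ generates a one-parameter group $\beta_u=\mathrm{Ad}\,e^{iuK}$. It preserves $\mathcal E$ and satisfies the estimate of the lemma for $|u|\le2\pi$.

## 3. Crystals and $R$-matrices

### 3.1 Modules

We use the conventions of [KMN1] and [KNO, §3] for $U_q'(\mathfrak g)$ and tensor products of crystals. A *polarization* is a positive definite symmetric form with $(t_iv,v')=(v,t_iv')$ and $(e_iv,v')=(v,q_i^{-1}t_i^{-1}f_iv')$. Our hypothesis is the following.

**(A)** *$W$ is a tensor product of one or more KR modules. Each factor has a polarization and a crystal pseudobase that is orthonormal at $q=0$. The crystal $B$ of $W$, taken modulo signs, is such that $B\otimes B$ is connected.*

In nonexceptional types, polarizations and pseudobases exist for all KR modules [OS]. Their crystals are simple [O], so all their tensor products are connected [AK]. For fundamental modules of any type see [K], [BN].

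The energy function $E$ vanishes on the square of the dominant extremal element and is invariant under $\tilde e_i$ for $i\ne0$. It increases by $1$ when $\tilde e_0$ acts on the first factor, and decreases by $1$ when $\tilde e_0$ acts on the second [KMN1].

### 3.2 The $R$-matrix

Let $W_z$ be $W$ with $e_0,f_0$ replaced by $ze_0,z^{-1}f_0$. Let $\check R(z)\colon W_z\otimes W\to W\otimes W_z$ be the intertwiner that fixes the square of the dominant extremal vector $w$. Where fractional powers of $q$ occur, we use a root of $q$ as the parameter.

**Proposition 3.1.** *For $0<q<1$ one can identify $W$ isometrically with $\mathbb C^B$ so that $R(u):=\check R(e^{iu})$ extends to a real analytic function of $(u,q)\in\mathbb R\times[0,1)$. It is unitary and satisfies $R(0)=1$, $R(u+2\pi)=R(u)$,*
$$R_k(u)R_{k+1}(u+v)R_k(v)=R_{k+1}(v)R_k(u+v)R_{k+1}(u),\tag{3.1}$$
*and $R(u)=e^{-iuE}$ at $q=0$.*

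*Proof.* Let $\mathcal O$ be the principal ideal domain of rational functions regular on $[0,1)$. For a KR factor, consider the $\mathcal O[q^{-1}]$-form generated by its dominant extremal vector. Its specialization at $0<q<1$ has the KR module as a quotient. The dimension of a KR module does not depend on $q$ ([N], [H]), so the specialization is simple, and the polarization stays nondegenerate. Intersect this form with the crystal lattice and choose an $\mathcal O$-basis lifting the crystal. Its Gram matrix is $1$ at $q=0$, hence positive definite on $[0,1)$. The Gram–Schmidt process gives the identification.

Since $B\otimes B$ is connected, $W\otimes W$ is simple [KMN1]. Hence $\check R(z)$ is unique, rational in $z$, and satisfies (3.1). The polarization pairs $W_z$ with $W_{1/z}$, so uniqueness gives $\check R(z)^T=\check R(1/z)^{-1}$. Thus $\check R(z)$ is unitary wherever it is defined, for real $q$ and $|z|=1$. In particular $z=1$ is not a pole, and $\check R(1)=1$.

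For fundamental modules, the nonzero poles of the normalized $R$-matrices have the form $\zeta q^m$, with $\zeta$ a root of unity and $m\in\mathbb Q$ (see [AK] and the list in [OhS]). By fusion the same holds for $W$. Unitarity excludes $m=0$. So there is a product $d(z)$ of factors $1-\zeta q^mz^{\pm1}$, with $m>0$, such that $d(z)\check R(z)$ is a Laurent polynomial in $z$. Its coefficients are meromorphic in $q$ near $[0,1)$. They are bounded by unitarity, hence analytic. Since $d\ne0$ for $|z|=1$ and $0\le q<1$, the function $R$ is analytic.

At $q=0$ the matrix $\check R(z)$ commutes with the Kashiwara operators and fixes $w\otimes w$. The connectedness of $B\otimes B$ and the definition of $E$ give $\check R(z)=z^{-E}$. ∎

Thus $h=iR'(0)$ is self-adjoint, and $h=E$ at $q=0$. Sections 4 and 5 use only the properties listed in Proposition 3.1.

### 3.3 Cycles

A cyclic word in $B$ is a *minimal cycle* if its mean energy is $\bar E$.

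**Lemma 3.2.** *There is $\chi\colon B\to\mathbb R$ such that*
$$\nu(b\otimes b'):=E(b\otimes b')-\bar E+\chi(b)-\chi(b')$$
*is positive on the defects and zero on all other pairs.*

*Proof.* Give the edge $b\to b'$ the length $E(b\otimes b')-\bar E$, decreased by $\epsilon$ if it is a defect. For small $\epsilon>0$ no simple cycle has negative length. Let $\chi(b)$ be the least length of a path from a fixed vertex to $b$. Then $\nu\ge0$, and $\nu\ge\epsilon$ on defects. Along a minimal cycle the values of $\nu$ add up to $0$, so they vanish. ∎

We regard $\nu$ as a diagonal two-site operator. The sum $\mathcal N:=\sum_k\nu_k$ gives on rings the operator $\mathcal N_L$ of §1. Let $\nu_{\min}$ be the least positive value of $\nu$.

## 4. The integer charge

**Theorem 4.1.** *For $0\le q<1$ there is a self-adjoint $n\in\mathcal E$ with the following properties.*

(i) *$[H,N]\equiv0$ and $\alpha^N_{2\pi}=\mathrm{id}$.*

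(ii) *There are $c,C>0$ such that every translation invariant state $\psi$ satisfies*
$$c\,\bigl(\psi(n)-e(N)\bigr)\le\psi(h)-e(H)\le C\,\bigl(\psi(n)-e(N)\bigr).$$

(iii) *$\mu(N)\equiv\mathcal N$ for an automorphism $\mu$ generated by a family in $\mathcal E$.*

The three parts are proved in the next three subsections. It suffices to consider $|u|\le2\pi$.

### 4.1 Construction

Put $j:=iR'R^{-1}$ and $\tilde j:=iR^{-1}R'$. For $l\le m$ let
$$S=S_{l,m}(u):=R_l(u)R_{l+1}(u)\cdots R_m(u),$$
and let $S^{[k]}$ be this product with $R_k$ replaced by $iR_k'$. Thus $S^{[l]}=j_lS$, $S^{[m]}=S\tilde j_m$ and $\sum_kS^{[k]}=iS'$. Differentiating (3.1) at $v=0$ gives
$$Sh_k-h_{k+1}S=S^{[k]}-S^{[k+1]}\qquad(l\le k<m).$$
Summing these relations with the weights $1$ and $k$, we obtain
$$S\Bigl(\sum_{l\le k<m}h_k+\tilde j_m\Bigr)=\Bigl(j_l+\sum_{l<k\le m}h_k\Bigr)S,\tag{4.1}$$
$$iS'=S\Bigl(\sum_{l\le k<m}k\,h_k+m\tilde j_m\Bigr)-\Bigl((l-1)j_l+\sum_{l<k\le m}(k-1)h_k\Bigr)S.\tag{4.2}$$

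By (4.2), $S=V_2V_1^{-1}$, where $V_1$ and $V_2$ solve $V'=iK(u)V$, $V(0)=1$, with $K(u)$ the first and the second bracket respectively. Both brackets satisfy the hypothesis of Lemma 2.3. This has two consequences.

First, $\mathrm{Ad}\,S_{l,m}(u)$ obeys the localization estimate of that lemma, uniformly in $l$ and $m$. Second,
$$T_u:=\lim_{l\to-\infty,\ m\to\infty}\mathrm{Ad}\,S_{l,m}(u)=(\tau\beta_u\tau^{-1})\,\beta_{-u}.\tag{4.3}$$
As a limit of the products $S_{l,m}$, the automorphism $T_u$ commutes with $\tau$, and $T_{2\pi}=\mathrm{id}$. By (4.1) it commutes with $\alpha_t^H$.

Let $A_s:=\mathrm{Ad}\,S_{-s,-1}(j_0)$ for $s\geq1$, and $A_0:=j_0$. The $A_s$ are exponentially localized near $0$, uniformly in $s$. Hence $\|A_{s+1}-A_s\|=\|[R_{-s-1},A_s]\|\le Ce^{-as}$, and
$$h(u):=\lim_{s\to\infty}A_s$$
is a self-adjoint family in $\mathcal E$, with $h(0)=h$. Let $H(u)$ be its sum. Since $iS'S^{-1}=\sum_k\mathrm{Ad}\,S_{l,k-1}(j_k)$, passing to the limit gives
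$$\partial_uT_u(A)=-i[H(u),T_u(A)]\qquad(A\in\mathcal E).\tag{4.4}$$

We can also differentiate the right side of (4.3). The generator of $\tau\beta_u\tau^{-1}$ is $K-H$, so we get (4.4) with $\sum_k\tau\beta_u\tau^{-1}(h_k)$ in place of $H(u)$. As $H$ and $H(u)$ are translation invariant, it follows that
$$\sum_k\beta_u(h_k)\equiv H(u),\qquad \beta_u\,\alpha_t^H\,\beta_{-u}=\alpha_t^{H(u)}.\tag{4.5}$$

Differentiating $T_u\alpha^H_t=\alpha_t^HT_u$ gives $[H(u),H]\equiv0$. Conjugating by $\beta_v$ gives $[H(u+v),H(v)]\equiv0$. So the derivations in (4.4) commute, and $T_u$ is the flow of $\int_0^uH(v)\,dv$ at time $-1$. We define
$$n:=\frac1{2\pi}\int_0^{2\pi}h(u)\,du .$$
Then $\alpha^N_{-2\pi}=T_{2\pi}=\mathrm{id}$. This proves (i).

### 4.2 Comparison of $H$ and $N$

Fix $u$, and let $\omega$ be a translation invariant state minimizing $h(u)$. By (d) and (4.5), the state $\omega\circ\beta_u$ is a ground state of $H$.

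Let $\psi$ be any translation invariant state, and let $M$ be a large integer. Let $\phi$ be the product of $\psi$ on $J=[M,2M]$ and $\omega$ on the complement. Put
$$\Delta:=\phi-\omega,\qquad\epsilon_k:=\Delta(\beta_u(h_k)).$$
Since $\Delta$ vanishes on operators supported outside $J$, we have
$$\Delta(x)=\Delta\Bigl(\int V^*[V,x]\,dV\Bigr),\tag{4.6}$$
where $V$ runs over the unitaries on $J$. So the value of $\Delta$ on a formal sum depends only on the derivation that the sum defines. We apply this to (4.5) and to $\sum_kk\,\beta_u(h_k)\equiv K$, and find
$$\sum_k\epsilon_k=M\,(\psi-\omega)(h(u))+O(1),\qquad\sum_kk\,\epsilon_k=\tfrac32M^2\,(\psi-\omega)(h)+O(M).\tag{4.7}$$

Next we locate the $\epsilon_k$. The boost does not couple the sites $0$ and $1$, so $\epsilon_k=0$ for $k<0$. Put $k_1:=\lfloor M/\kappa\rfloor-2$ and $k_2:=\lceil2\kappa M\rceil+2$. For $0\le k<k_1$, Lemma 2.3 applied to $h_k$ gives $|\epsilon_k|\le Ce^{-aM}$. For $k>k_2$, the same lemma applied to $\beta_{-u}(V)$ in (4.6) gives $|\epsilon_k|\le Ce^{-ak}$. Hence both sums in (4.7) may be restricted to $[k_1,k_2]$.

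Finally, the sum of the $\epsilon_k$ over any interval is at least $-4\|h\|$. This is (c) for the ground state $\omega\circ\beta_u$, tested against the state obtained by replacing it with $\phi\circ\beta_u$ on that interval. Summation by parts over $[k_1,k_2]$ gives
$$\sum_k(k-k_1)\epsilon_k\ge-CM,\qquad\sum_k(k_2-k)\epsilon_k\ge-CM .$$
Insert (4.7), divide by $M^2$, and let $M\to\infty$:
$$\kappa^{-1}(\psi-\omega)(h(u))\ \le\ \tfrac32(\psi-\omega)(h)\ \le\ 2\kappa\,(\psi-\omega)(h(u)).$$

The left side is nonnegative for every $\psi$, so $\omega$ also minimizes $h$. Therefore $\psi(h)-e(H)$ and $\psi(h(u))-e(H(u))$ are comparable, uniformly in $u$ and $\psi$. In particular a minimizer of $h$ minimizes every $h(u)$, so $e(N)$ is the mean of $e(H(u))$. Integration over $u$ proves (ii).

### 4.3 Deformation to $q=0$

A dot denotes $\partial/\partial q$. We first check that $\dot n$ is a family in $\mathcal E$. We have
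$$\dot A_s=\mathrm{Ad}\,S_{-s,-1}(\partial_qj_0)+\sum_{l=1}^s\mathrm{Ad}\,S_{-s,-l-1}\bigl([\dot R_{-l}R_{-l}^{-1},A_l]\bigr),$$
where an empty product is $1$. The $l$-th commutator is supported in $[-l,1]$ and has norm at most $Ce^{-al}$. By the localization estimate, $\dot A_s$ converges, locally uniformly in $(u,q)$, to a family in $\mathcal E$.

Write $\alpha_t=\alpha_t^N$, and set
$$y:=\frac1{2\pi}\int_0^{2\pi}\alpha_t(\dot n)\,dt,\qquad d:=\frac1{2\pi}\int_0^{2\pi}t\,\alpha_t(\dot n)\,dt .$$
Differentiating $\alpha_{2\pi}=\mathrm{id}$ in $q$ by Duhamel's formula gives $Y\equiv0$. Integration by parts gives $i[N,d]=\dot n-y$. Therefore
$$\dot N+i[D,N]\equiv0 .$$
Define $\mu=\mu_q$ by $\mu_0=\mathrm{id}$ and $\dot\mu(x)=\mu(i[D,x])$. Then $\partial_q\,\mu(N)\equiv0$.

At $q=0$ all the $R_k(u)$ are diagonal, so $h(u)=n=E$. By Lemma 3.2 the sum with density $E$ is equivalent to $\mathcal N$. Hence $\mu(N)\equiv\mathcal N$, and Theorem 4.1 is proved. ∎

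## 5. The spectrum

Put $\mathfrak e:=e(H)$ and $\hat h:=\mu(h)$. By Theorem 4.1 and Lemma 2.1 we have $[\hat H,\mathcal N]\equiv0$, and every translation invariant state $\psi$ satisfies
$$c\,\psi(\nu)\le\psi(\hat h)-\mathfrak e\le C\,\psi(\nu).\tag{5.1}$$

### 5.1 The infinite chain

The first assertion of Theorem 1.2 (ii) follows from (5.1) and (d).

For the second, let $\omega$ be any ground state and put $\psi:=\omega\circ\mu^{-1}$. Comparing $\omega$ with a minimizer by (c), we get $\sum_{k\in J}\psi(\hat h_k)\le\mathfrak e|J|+C$ for all intervals $J$. Lemma 2.2 for $\hat h-c\nu$ gives $\sum_{k\in J}\psi(\hat h_k-c\nu_k)\ge\mathfrak e|J|-C$. Hence $\sum_k\psi(\nu_k)<\infty$.

### 5.2 Rings

Lemma 2.2 transfers (5.1) to rings only with an error of order one, which could hide the gap. The next proposition removes this error by cutting the ring at a place free of defects.

**Proposition 5.1.** *Let $g\in\mathcal E$ be self-adjoint with $[G,\mathcal N]\equiv0$. Suppose that $0\le\psi(g)\le C\psi(\nu)$ for all translation invariant states $\psi$. Then for every $\delta>0$ there is $a>0$ such that*
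$$G_L\ge-\delta\,\mathcal N_L-e^{-aL}\qquad\text{for large }L.$$

*Proof.* By (b) and Lemma 2.1, $[G_L,\mathcal N_L]=O(e^{-aL})$; the scalar term vanishes because a commutator is traceless. The eigenvalues of $\mathcal N_L$ differ by integers. Averaging over conjugation by $e^{it\mathcal N_L}$, $0\le t\le2\pi$, shows that $G_L$ is block diagonal up to $O(e^{-aL})$. So it suffices to estimate $\langle\Psi,G_L\Psi\rangle$ for unit vectors with $\mathcal N_L\Psi=s\Psi$.

Lemma 2.2, applied to $g$ and to $C\nu-g$, gives a constant $C_0$ with
$$-C_0\le G_L\le C\mathcal N_L+C_0.\tag{5.2}$$
This settles the case $s\ge C_0/\delta$. Assume $s<C_0/\delta$ from now on.

*Step 1: a window without defects.* Put $m:=\lfloor\sqrt L\rfloor$ if $s>0$, and $m:=\lfloor L/20\rfloor$ if $s=0$. Let $P$ be the projection onto the words with no defect inside $J=[-3m,3m]$. Averaging over the position of $J$ and rotating the ring, we may assume
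$$\|(1-P)\Psi\|^2\le\frac{6ms}{\nu_{\min}L}.$$
The projection $P$ commutes with $\mathcal N_L$, and by (5.2) the block of $G_L$ in question is bounded uniformly in $L$. So replacing $\Psi$ by $P\Psi$ changes the expectation by $O(L^{-1/4})$ if $s>0$, and not at all if $s=0$. We assume $P\Psi=\Psi$ and $\|\Psi\|\le1$.

We also replace $g$ by $g':=\Pi_{m/2}g$, at a cost of $O(e^{-am})$ per site. Let $\mathcal D$ be the map that deletes the matrix entries between different words on $[-m,m]$.

*Step 2: the diagonal part.* Write $\Psi=\sum_x\Psi_x$, where $\Psi_x$ has the fixed word $x$ on $[-m,m]$. Cut the ring between the sites $0$ and $1$, and repeat the normalized vector $\Psi_x$ periodically along the line. A term $g'_k$ that crosses a cut lies inside the fixed word. So the energy per period of this state is exactly the expectation of $G'_L$ in the normalized $\Psi_x$. Since the density of $g$ is nonnegative, summing over $x$ gives
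$$\langle\Psi,\mathcal D(G'_L)\Psi\rangle\ge-CLe^{-am}.$$

*Step 3: the off-diagonal part.* The self-adjoint operator $Z:=G'_L-\mathcal D(G'_L)$ is supported in $[-2m,2m]$. We claim that $\|PZP\|\le Cme^{-am}$.

Both $P$ and $Z$ preserve the word on $J\setminus[-2m,2m]$. So it suffices to bound $\langle\xi,Z\xi\rangle$ for a unit vector $\xi$ on $J$ that is a combination of defect-free words agreeing outside $[-2m,2m]$. Every pair that is not a defect lies on a minimal cycle. Hence a defect-free word of bounded length leads from the common last letter of these words back to their common first letter.

Append this word to $\xi$ and repeat the result periodically. Do the same with the mixed state $\mathcal D(|\xi\rangle\langle\xi|)$. Both periodic states are free of defects, so by hypothesis the density of $g$ vanishes in both. Their energies per period for $g'$ are therefore $O(me^{-am})$. The difference of these two energies is $\langle\xi,Z\xi\rangle$, which proves the claim.

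Together, the three steps give $\langle\Psi,G_L\Psi\rangle\ge-Ce^{-aL}$ for $s=0$. For $0<s<C_0/\delta$ they give $\langle\Psi,G_L\Psi\rangle\ge-o(1)$. This is at least $-\delta s$ for large $L$, since $s\ge\nu_{\min}$. ∎

By (5.1), the proposition applies to $g=\hat h-\mathfrak e-c\nu$ and to $g=C\nu-\hat h+\mathfrak e$. With $\delta=c/2$ we obtain
$$\tfrac c2\,\mathcal N_L-e^{-aL}\le\hat H_L-\mathfrak eL\le(C+\tfrac c2)\,\mathcal N_L+e^{-aL}.$$
Let $U_L$ solve $\dot U_L=-iD_LU_L$, with $U_L=1$ at $q=0$. By (b), $U_L^*H_LU_L=\hat H_L+O(e^{-aL})$. This proves the inequality of Theorem 1.2 (i). The statement on eigenvalues follows by the min-max principle. ∎

## 6. Perfect crystals

### 6.1 Paths

Let $B$ be perfect of level $\ell$, and let $\mathbf c$ be the canonical central element. We recall from [KMN1] that $\langle\mathbf c,\varepsilon(b)\rangle\ge\ell$ for all $b\in B$. The maps $\varepsilon$ and $\varphi$ are bijections from the set $B^{\min}$, where equality holds, onto $P_\ell^+$. Put $\sigma:=\varepsilon\circ\varphi^{-1}$. The path $p_\lambda\colon\mathbb Z\to B^{\min}$ is defined by
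$$\varphi(p_\lambda(0))=\lambda,\qquad\varphi(p_\lambda(k))=\varepsilon(p_\lambda(k+1)).$$
Distinct paths $p_\lambda$ differ at every site, and $p_\lambda$ has period $L$ if and only if $\sigma^L\lambda=\lambda$.

By [KMN1], and [JMMO] for $A_1^{(1)}$, there is an isomorphism $B(\lambda)\cong B(\sigma\lambda)\otimes B$. It identifies $B(\lambda)$ with the half-infinite paths $p=\cdots\otimes p(-1)\otimes p(0)$ that agree with $p_\lambda$ far to the left. The number of operators $\tilde f_0$ needed to reach $p$ from the highest weight element $u_\lambda$ is
$$\deg p=\sum_{k\ge1}k\,\bigl(E(p(-k)\otimes p(1-k))-E(p_\lambda(-k)\otimes p_\lambda(1-k))\bigr).$$
The weights of $B(\lambda)$ have square length at most $(\lambda,\lambda)$ [Kac, Proposition 11.4]. So, for any norm on the classical weights,
$$\deg p\ge0,\qquad|\mathrm{wt}\,p|^2\le C(1+\deg p).\tag{6.1}$$

**Theorem 6.1.** *The bi-infinite paths without defects are exactly the $p_\lambda$, $\lambda\in P_\ell^+$.*

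*Proof.* Let $y=b_1\otimes\cdots\otimes b_m$ be a cyclic word with mean energy $E_y$. Repeating it if necessary, we assume $m\ge2$ and $\sigma^m=\mathrm{id}$. Let $E_\lambda$ be the mean energy of $p_\lambda$. The element $u_\lambda\otimes y^{\otimes s}$ of $B(\lambda)$ has classical weight $\lambda+s\,\mathrm{wt}\,y$ and degree
$$\tfrac12m^2s^2(E_y-E_\lambda)+O(s).$$
By (6.1), $E_y\ge E_\lambda$, and equality forces $\mathrm{wt}\,y=0$. Thus every $p_\lambda$ is free of defects, and every minimal cycle has weight zero.

Write $\nu(p)$ for the sum of $\nu$ along a half-infinite path $p\in B(\lambda)$. A finite word decomposes into simple cycles and a remainder of bounded length. Each of these cycles either has weight zero or contains a defect. Hence
$$|\mathrm{wt}\,p|\le C(1+\nu(p)).\tag{6.2}$$

Moreover, $\nu(p)$ does not change when $\tilde e_i$ acts at a site other than the last one. Indeed, the operator then acts on the second factor of one adjacent pair and on the first factor of the next, and the two changes of $E$ cancel.

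Now let $y$ be a minimal cycle. Put $\eta:=\varepsilon(y)=\varphi(y)$. Its level is at least $\ell$, since $\eta\ge\varepsilon(b_1)$. Suppose that the level is greater than $\ell$.

For $p\in B(\lambda)$ the weight $\theta:=\mathrm{wt}\,p-\eta$ then has negative level, so $k:=-\langle\alpha_i^\vee,\theta\rangle>0$ for some $i$. The tensor product rule gives
$$\varepsilon_i(p\otimes y)\ge k,\qquad\varphi_i(p\otimes y)\ge\varphi_i(y)=\varepsilon_i(y).$$
Hence $p':=\tilde e_i^{\,k}(p\otimes y)$ is an element of $B(\lambda)\otimes B^{\otimes m}\cong B(\lambda)$, and $\tilde e_i^{\,k}(p\otimes y\otimes y)=p'\otimes y$. It follows that
$$\nu(p'\otimes y)=\nu(p\otimes y\otimes y)=\nu(p\otimes y),\qquad\mathrm{wt}\,p'-\eta=s_i\theta .$$

Iterate this construction. We obtain paths $p\otimes y$ with constant $\nu$, and weights $\theta_0,\theta_1,\dots$. Lifted to affine weights, the $\theta_j$ form a strictly increasing sequence in one Weyl group orbit. They have the same square length and the same nonzero level, so they remain distinct modulo the null root. Their classical parts are therefore unbounded, which contradicts (6.2).

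So $\eta$ has level $\ell$. From $\varepsilon(b_1)\le\varepsilon(b_1\otimes b_2)\le\eta$ we conclude that $b_1\in B^{\min}$ and $\varepsilon(b_2)\le\varphi(b_1)$. Comparing levels gives $\varepsilon(b_2)=\varphi(b_1)$. The same holds for every rotation of $y$, so $y$ is a segment of some $p_\lambda$. ∎

### 6.2 Proof of Theorem 1.3

By Theorem 6.1, a state without defects is supported, on each finite interval, on the words $p_\lambda$. These words differ at every site, so the state is a convex combination of the product states $p_\lambda$. Theorem 1.2 (ii) now gives Conjecture 1.1 (i).

The kernel of $\mathcal N_L$ is spanned by the words $p_\lambda$ with $\sigma^L\lambda=\lambda$, and its other eigenvalues are at least $\nu_{\min}$. Theorem 1.2 (i) gives Conjecture 1.1 (ii), with $\gamma=c\,\nu_{\min}/2$.

The same inequality shows that $\langle U_L^*\Psi,\mathcal N_LU_L^*\Psi\rangle=O(e^{-aL})$ for every unit vector $\Psi$ in the low-lying subspace. This subspace has the same dimension as $\ker\mathcal N_L$, so it has an orthonormal basis $\Omega_\lambda=U_Lp_\lambda+O(e^{-aL})$. By (b),
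$$\langle\Omega_\lambda,A\,\Omega_{\lambda'}\rangle=\langle p_\lambda,\Pi_{L/4}\mu(A)\,p_{\lambda'}\rangle+O(e^{-aL})=\delta_{\lambda\lambda'}\,\omega_\lambda(A)+O(e^{-aL}).$$
This completes the proof. ∎

### 6.3 Examples

For $A_1^{(1)}$ and $\dim W=\ell+1$, $H$ is the integrable antiferromagnetic XXZ chain of spin $\ell/2$. It has exactly $\ell+1$ pure periodic ground states for every $0<q<1$. On long even rings, $\ell+1$ nearly degenerate levels lie below a uniform gap.

In nonexceptional types, the KR crystal $B^{r,\ell c_r^\vee}$ is perfect of level $\ell$ [FOS], with $c_r^\vee$ as in [KNO]. Theorem 1.3 thus applies at every node and every level.

Theorem 1.2 also settles non-perfect cases. The crystal of the vector representation of $C_n^{(1)}$ [KNO, §4.4] is
$$B=\{1<\dots<n<\bar n<\dots<\bar1\},$$
and $E(b\otimes b')$ equals $-1$ for $b<b'$ and $0$ otherwise. Every minimal cycle is a repetition of $1,\dots,n,\bar n,\dots,\bar1$. Hence this chain has exactly $2n$ pure periodic ground states. On long rings with $2n\mid L$, it has $2n$ nearly degenerate levels below a uniform gap.
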